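\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,fullpage,enumitem,hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}[remark]{Definition}
\newtheorem{notation}[remark]{Notation}
\newtheorem{conventions}[remark]{Conventions}
\theoremstyle{plain}
\newtheorem{theorem}[remark]{Theorem}
\newtheorem{lemma}[remark]{Lemma}
\newtheorem{corollary}[remark]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
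\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Every manifold is a leaf of an algebraic foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for each $n$, a single nonsingular algebraic foliation on a smooth projective variety over $\Q$ has every connected $n$-manifold among its real leaves. In particular, Sondow's question whether every manifold is a leaf in a closed manifold has a positive answer even for real-analytic foliations. Compactness is achieved by an algebraic form of the conformal zooming with which M\"uller and Nardmann produce metrics of bounded geometry. It shows more generally that the real or complex leaves of any algebraic foliation on a smooth affine variety reappear in a nonsingular foliation on a projective variety. The topology of the leaves is supplied by a completely integrable polynomial system whose solutions approximate every smooth function on $\R^m$ in the fine $C^1$-topology; we derive it from the universal differential equation of Bournez and Pouly.
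\end{abstract}

\maketitle

\section{Introduction. Statement of results}\label{intro}

By the theorem of Nash and Tognoli \cite{Nash,Tognoli}, each closed manifold is diffeomorphic to a nonsingular real algebraic set. This cannot extend to all open manifolds, since there are too many of them. But one can replace algebraic equations by algebraic \emph{differential} equations and ask: Which manifolds are leaves of algebraic foliations on compact real algebraic manifolds?

This is the most rigid form of the realization problem posed by Sondow \cite{Sondow} in 1975, which asks for the manifolds that are leaves of foliations of closed manifolds. Cantwell--Conlon \cite{CC} realized all surfaces in $C^\infty$ foliations of codimension one. In dimensions $\geq3$, Ghys \cite{Ghys} and Inaba--Nishimori--Takamura--Tsuchiya \cite{INTT} found manifolds that are not leaves in codimension one; further examples are due to Attie--Hurder \cite{AH} and Meni\~no Cot\'on--Schweitzer \cite{MS}. For higher codimension, the problem is listed as open in \cite{Schweitzer}, with no requirement of analyticity. Meni\~no Cot\'on \cite{Menino} has realized certain non-leaves of $C^2$ codimension-one foliations in codimension two. \'Alvarez L\'opez--Barral Lij\'o \cite{AB1,AB2} have realized every manifold in a compact foliated \emph{space}, which need not be a manifold and has no transverse differentiable structure. We show here that \emph{all} manifolds are leaves of algebraic foliations, and that one foliation per dimension is enough.

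\begin{conventions}
$0\in\N$ and $n\geq1$. Manifolds are $C^\infty$, Hausdorff, second countable, and have no boundary. Varieties are defined over a subfield $K$ of $\C$ and are geometrically integral. The letter $\K$ stands for $\R$ or $\C$, where $K\subseteq\K$ is understood. For a smooth map $a$ from $\R^m$ to a euclidean space we put $|a|_1:=|a|+|da|$; this is a function on $\R^m$. The sets $\{b\mid |b-a|_1<\eps\}$ with $\eps\in C^0(\R^m,\R_{>0})$ form a neighborhood basis of $a$ in the \textbf{fine $C^1$-topology}.
\end{conventions}

\begin{definition}
An $n$-dimensional \textbf{algebraic foliation} on a smooth variety $X$ over $K$ is an algebraic rank-$n$ subbundle $\F\subseteq TX$, defined over $K$, whose local sections are closed under the Lie bracket. Thus we allow no singularities, not even at complex points. By the Frobenius theorem, $\F$ induces a $\K$-analytic foliation of the manifold $X(\K)$. Its leaves are the \textbf{$\K$-leaves} (real or complex leaves) of $\F$.
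\end{definition}

\begin{theorem}\label{main}
For every $n$, there exist a smooth projective variety $X_n$ over $\Q$ with connected real locus and an $n$-dimensional algebraic foliation $\F_n$ on $X_n$ such that every connected $n$-manifold is diffeomorphic to a real leaf of $\F_n$. This leaf can be chosen embedded, with trivial holonomy, and such that every other leaf in its closure is diffeomorphic to a product of circles and lines.
\end{theorem}

\begin{corollary}\label{analytic}
For every $n$, some closed connected real-analytic manifold carries a real-analytic foliation in which every connected $n$-manifold occurs as a leaf.
\end{corollary}
\begin{proof}
Take $X_n(\R)$ with the foliation induced by $\F_n$.
\end{proof}

\noindent\emph{Remark 1.} For instance, $\F_3$ contains the non-leaves of \cite{Ghys,INTT}, and $\F_4$ contains all exotic $\R^4$'s. Whether an exotic $\R^4$ can be a leaf at all is asked in the introduction of \cite{MS}.

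\medskip\noindent\emph{Remark 2.} For $n\geq3$, the codimension cannot be one, by \cite{Ghys}. The codimension that our proof yields is very large, and we do not determine the least possible value. In particular, we do not decide whether codimension two suffices.

\begin{remark}
The usual sources of complicated leaves do not lead to \ref{analytic}. Cutting and pasting with bump functions destroys analyticity. The suspension of an analytic action of a countable group on a closed manifold $T$ has only countably many diffeomorphism types of leaves, because only countably many subgroups are stabilizers of points. Indeed, the ring of analytic functions on $T$ is noetherian \cite{Frisch}. So the fixed point set of a stabilizer $S$ equals that of a finite subset $S_0\subseteq S$. Then $S$ consists of the group elements that fix this set pointwise, and is therefore determined by $S_0$.
\end{remark}

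A leaf in a closed manifold has bounded geometry. Any proof of \ref{main} must therefore put such a metric on each manifold, as Greene \cite{Greene} did first. M\"uller and Nardmann \cite{MN} showed that a conformal change $g\mapsto\e^{2u}g$ of an arbitrary metric does this, and our proof starts from their idea. The quantities they have to control are \emph{flatzoomers}: they are bounded by $\e^{-\alpha u}$ times a polynomial in $u$ and its derivatives. The key step \cite[Lemma 4.3]{MN} controls these by taking for $u$ a large multiple of a logarithm, $u=-j\ln s$. Raising $j$ increases the order to which $\e^{-\alpha u}$ vanishes at $s=0$, but not the order of the poles of the derivatives of $u$. This mechanism needs no bump functions, and it makes sense in algebraic geometry. We zoom into an affine variety by a polynomial map of large degree and wrap the result around a torus. The leaves then become flat at infinity so quickly that the foliation extends to a compactification:

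\begin{theorem}\label{zoom}
Let $\G$ be an $n$-dimensional algebraic foliation on a smooth affine variety $W$ over $K$. Then there exist a smooth projective variety $Y$ over $K$ containing $W$ as a dense open subset, a power $Z$ of the elliptic curve $C\colon\eta^2=\xi^3+\xi$, and an $n$-dimensional algebraic foliation $\F$ on $Y\times Z$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item\label{z1} There is a $\K$-analytic diffeomorphism of $W(\K)\times Z(\K)$ which maps $\Lambda\times\{z\}$ onto a $\K$-leaf of $\F$, for every $\K$-leaf $\Lambda$ of $\G$ and every $z\in Z(\K)$.
\item\label{z2} Each remaining $\K$-leaf of $\F$ is a coset of a connected Lie subgroup in a fiber $\{y\}\times Z(\K)$ with $y\notin W(\K)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Every complex leaf of an algebraic foliation on a smooth complex affine variety $W$, and in particular $W$ itself if $\dim W\geq1$, is biholomorphic to a leaf of a nonsingular holomorphic foliation on a projective manifold.
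\end{corollary}
\begin{proof}
Use \ref{zoom} with $K=\C$; for the special case, take $\G=TW$.
\end{proof}

When $W$ is a curve, the foliations in \ref{zoom} are of the same kind as the turbulent foliations of elliptic surfaces \cite{Brunella}, the holomorphic relatives of Reeb's turbulization.

After \ref{zoom}, it remains to find an algebraic foliation on an \emph{affine} variety that contains all $n$-manifolds. We obtain the manifolds as components of zero sets of functions which all solve the same differential equations.

\begin{definition}\label{system}
A \textbf{polynomial system on $\R^m$} consists of a number $D\in\N$ and a $(D\times m)$-matrix $p$ with entries in $\Q[x_1,\dots,x_m,y_1,\dots,y_D]$ such that the vector fields
\[
V_i:=\partial_{x_i}+\sum_{\alpha=1}^Dp_{\alpha i}\,\partial_{y_\alpha}\qquad(1\leq i\leq m)
\]
commute. A \textbf{solution} is a smooth map $y\colon\R^m\to\R^D$, defined on all of $\R^m$, with $dy=p(x,y)\,dx$. For $h\in\Q[x,y]^k$, we let $\Out(p,h)\subseteq C^\infty(\R^m,\R^k)$ be the set of all maps $x\mapsto h(x,y(x))$, where $y$ is a solution.
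\end{definition}

\begin{theorem}\label{universal}
For all $m,k\geq1$, there are a polynomial system $p$ on $\R^m$ and an $h\in\Q[x,y]^k$ such that $\Out(p,h)$ is dense in $C^\infty(\R^m,\R^k)$ with respect to the fine $C^1$-topology.
\end{theorem}

For $m=1$ and the fine $C^0$-topology, this is the theorem of Bournez and Pouly \cite{BP}, which answered a question of Rubel \cite{Rubel}. We use their theorem as an input. The passage to several variables labels small cubes by sums of functions of one variable, as in Kolmogorov's superposition theorem \cite{Kolmogorov}; on compact sets, Buck \cite{Buck} used that theorem to obtain an algebraic partial differential equation with dense solution set. To handle the noncompactness of $\R^m$, we borrow a second device from \cite{Greene,MN}: functions with plateaus of freely chosen heights along a compact exhaustion.

\medskip
Section \ref{seczoom} proves Theorem \ref{zoom}, and Section \ref{secuniv} proves Theorem \ref{universal}. They are independent of each other, and are combined in Section \ref{secmain}.

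\section{Algebraic flatzooming}\label{seczoom}

We first shear a foliation along a map to an abelian variety. Then we choose the map so that the sheared foliation extends to infinity.

\begin{notation}
We fix a nonzero invariant vector field on $C$ defined over $\Q$. It identifies the tangent spaces of $Z:=C^N$ with $\Aff^N$, and the constant vector fields commute. The exponential map of the commutative Lie group $Z(\K)$ is denoted by $\exp\colon\K^N\to Z(\K)$. The group $Z(\R)$ is an $N$-torus, because $\xi^3+\xi$ has only one real zero.
\end{notation}

\begin{lemma}\label{shear}
Let $\G$ be an algebraic foliation on a smooth variety $W$, let $f\colon W\to\Aff^N$ be a morphism. Then the subbundle $\G_f$ of $T(W\times Z)$ whose fiber at $(w,z)$ is $\{(v,df(v))\mid v\in\G_w\}$ is an algebraic foliation. Its $\K$-leaves are the images of the sets $\Lambda\times\{z\}$, for the $\K$-leaves $\Lambda$ of $\G$, under the diffeomorphism
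\[
\Psi(w,z):=\big(w,\,z+\exp f(w)\big).
\]
\end{lemma}
\begin{proof}
Local sections $v,v'$ of $\G$ satisfy $[(v,vf),(v',v'f)]=([v,v'],[v,v']f)$, and the differential of $\Psi$ maps $(v,0)$ to $(v,df(v))$.
\end{proof}

\begin{notation}
Let $T_0,\dots,T_\ell$ be homogeneous coordinates on $\Proj^\ell$, let $\Omega_b:=\{T_b\neq0\}$. On $\Aff^\ell=\Omega_0$ we use the functions $x_a:=T_a/T_0$; thus $x_0=1$. The function $s_b:=T_0/T_b$ is regular on $\Omega_b$, with zero set $\Omega_b\setminus\Aff^\ell$. For $j\geq1$ and $N:=\ell(\ell+1)$, the \textbf{zoom map} $f_j\colon\Aff^\ell\to\Aff^N$ has the components
\[
x_ax_b^j\qquad(1\leq a\leq\ell,\quad 0\leq b\leq\ell).
\]
\end{notation}

The next lemma says that $f_j$ stretches all directions by the same order of magnitude.

\begin{lemma}\label{isotropic}
For $0\leq b\leq\ell$, the matrix $J_b:=s_b^j\,Df_j$ extends regularly to $\Omega_b$ and has rank $\ell$ at every point of $\Omega_b$.
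\end{lemma}
\begin{proof}
The entries of the Jacobian $Df_j$ are polynomials of degree $\leq j$. Multiplied by $s_b^j$, they become forms of degree $j$ divided by $T_b^j$, which are regular on $\Omega_b$. For a vector $\zeta=(\zeta_1,\dots,\zeta_\ell)$ and $\zeta_0:=0$, the component of $J_b\zeta$ with index $(a,b)$ is
\[
\zeta_a+j\,\frac{T_a}{T_b}\,\zeta_b .
\]
Assume $J_b\zeta=0$. Then $\zeta_b=0$: by convention if $b=0$, and by taking $a=b$ otherwise. It follows that all $\zeta_a$ vanish.
\end{proof}

We need resolution of singularities in the following form.

\begin{theorem}[Hironaka \cite{Hironaka}; see also {\cite[Chapter 3]{Kollar}}]\label{resolution}
For every projective variety $\overline W$ over $K$, there are a smooth projective variety $Y$ over $K$ and a birational morphism $Y\to\overline W$ which is an isomorphism over the smooth locus of $\overline W$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{zoom}]
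We embed $W$ as a closed subvariety in some $\Aff^\ell$. Then $\G$ is a subbundle of the trivial bundle $\cO_W^\ell$ and defines a Gauss map $W\to\Gr(n,\ell)$. Its graph is closed in $\Aff^\ell\times\Gr(n,\ell)$ and isomorphic to $W$. Let $\overline W$ be the closure of the graph in $\Proj^\ell\times\Gr(n,\ell)$, and let $Y\to\overline W$ be as in \ref{resolution}. We obtain a morphism $\pi\colon Y\to\Proj^\ell$ with $\pi^{-1}(\Aff^\ell)=W$. Pulling back the tautological bundle of the Grassmannian, we also obtain a rank-$n$ subbundle $E\subseteq\cO_Y^\ell$ with $E|_W=\G$. We omit $\pi$ from the notation when we pull back functions.

We cover $Y$ by finitely many affine open sets $O$ such that $\pi(O)$ lies in some $\Omega_b$ and $E|_O$ has a frame $e_1,\dots,e_n$. On $O\cap W=\{s_b\neq0\}$, each $e_i$ is a section of $\G$, hence a regular vector field; as such we denote it by $v_i$. For some $r\in\N$, the fields $s_b^rv_i$ extend to regular vector fields on $O$. One $r$ works for all the finitely many $O$ and $i$.

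Neither $Y$ nor $r$ involves the zoom map. So we may now choose $j:=r+1$ and $f:=f_j|_W$. On $O\times Z$, consider the regular vector fields
\begin{equation}\label{frame}
w_i:=\big(s_b^jv_i,\;J_be_i\big)\qquad(1\leq i\leq n).
\end{equation}
By \ref{isotropic}, their second components are linearly independent at every point. Hence they span a rank-$n$ subbundle of $T(O\times Z)$. Over $O\cap W$ we have $w_i=s_b^j\cdot(v_i,df(v_i))$, so this subbundle equals $\G_f$ there. Two subbundles that agree on a dense open set agree everywhere. The subbundles for the different $O$ therefore fit together to a subbundle $\F\subseteq T(Y\times Z)$ which extends $\G_f$. The bracket induces a bundle morphism $\bigwedge^2\F\to T(Y\times Z)/\F$. It vanishes on $W\times Z$ by \ref{shear}, and thus everywhere. So $\F$ is an algebraic foliation.

At a $\K$-point $y$ of $O\setminus W$, the field $s_b^jv_i=s_b\cdot s_b^rv_i$ vanishes. By \eqref{frame}, $\F$ is then tangent to the closed submanifold $\{y\}\times Z(\K)$, and is given there by the constant subspace $J_b(y)E_y$ of $\K^N$. This fiber is thus a union of leaves, namely of the cosets of $\exp(J_b(y)E_y)$. Consequently $W(\K)\times Z(\K)$ is a union of leaves as well, and these are the leaves of $\G_f$. Now \ref{z1} follows from \ref{shear}, and \ref{z2} has just been shown.
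\end{proof}

\begin{remark}
For $\K=\R$, the construction is a conformal change up to bounded distortion. By \eqref{frame}, $\F$ projects injectively to the tangent spaces of $Z$. Any Riemannian metric on the compact manifold $Y(\R)\times Z(\R)$ thus measures a vector $(v,df(v))$ by $|df(v)|$, up to a bounded factor. Using \ref{isotropic} with an index $b$ for which $|x_b|$ is maximal, one sees that $|df(v)|$ is comparable to $(1+|x|^2)^{j/2}|v|$. So the leaf over $\Lambda$ is bi-Lipschitz equivalent to $(\Lambda,\e^{2u}g)$, where $g$ is induced by the euclidean metric and $u=\frac j2\ln(1+|x|^2)$.
\end{remark}

\section{A universal polynomial system}\label{secuniv}

Our starting point is the following result.

\begin{theorem}[Bournez--Pouly {\cite[Theorem 1.3]{BP}}]\label{BP}
There are a $d\geq1$ and a polynomial map $q\colon\R^d\to\R^d$ with rational coefficients such that for all $\varphi\in C^0(\R,\R)$ and $\eps\in C^0(\R,\R_{>0})$, some solution $\eta\colon\R\to\R^d$ of $\eta'=q(\eta)$ satisfies $|\eta_1-\varphi|\leq\eps$ on $\R$.
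\end{theorem}

We fix such a $q$. On $\R^d\times\R$, with coordinates $(\eta,z)$, we consider the vector field
\[
U:=\sum_{\beta=1}^dq_\beta(\eta)\,\partial_{\eta_\beta}+\eta_1\,\partial_z .
\]

\begin{lemma}\label{onevar}
Let $g\in C^\infty(\R)$, $c\in\R$ and $\delta\in C^0([c,\infty),\R_{>0})$. Then $U$ has an integral curve $(\eta,z)$, defined on $\R$, with $|z-g|\leq\delta$ and $|z'-g'|\leq\delta$ on $[c,\infty)$.
\end{lemma}
\begin{proof}
We may assume that $\delta$ is nonincreasing, and we extend it by a constant to $\R$. Theorem \ref{BP} gives an $\eta$ with $|\eta_1(s)-g'(s)|\leq\delta(s)\e^{-|s-c|}$ for all $s$. Put
\[
z(s):=g(s)-\int_s^\infty\big(\eta_1(\sigma)-g'(\sigma)\big)\,d\sigma .
\]
Then $z'=\eta_1$. For $s\geq c$, the integral has absolute value at most $\delta(s)\int_c^\infty\e^{-(\sigma-c)}d\sigma=\delta(s)$.
\end{proof}

From now on $m$ is fixed, and $C^\infty(\R^m)$ carries the fine $C^1$-topology.

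\begin{definition}
A set $\cA\subseteq C^\infty(\R^m)$ is \textbf{reachable} iff it is contained in the closure of $\Out(p,h)$ for one polynomial system $p$ and one $h\in\Q[x,y]$. For $\cA,\cB\subseteq C^\infty(\R^m)$, we write $\cA+\cB$ and $\cA\cB$ for the sets of all sums and products of an element of $\cA$ and an element of $\cB$, and
\[
\cA^\circ:=\{g\circ t\mid g\in C^\infty(\R),\ t\in\cA\}.
\]
\end{definition}

Subsets and closures of reachable sets are reachable. So is $\{h\}$ for each $h\in\Q[x]$, by taking $D=0$. The algebraic part of the next lemma is the familiar stability of polynomial differential equations under arithmetic and composition; cf.\ \cite[Section 2]{BP}.

\begin{lemma}\label{reach}
Let $\cA,\cB$ be reachable.
\begin{enumerate}[label=(\roman*)]
\item\label{r1} $\cA+\cB$ and $\cA\cB$ are reachable.
\item\label{r2} If every $t\in\cA$ satisfies $t(x)\to+\infty$ as $|x|\to\infty$, then $\cA^\circ$ is reachable.
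\end{enumerate}
\end{lemma}
\begin{proof}
\ref{r1} Two polynomial systems in disjoint sets of $y$-variables form together a polynomial system, whose solutions are the pairs of solutions. We add or multiply the two polynomials $h$. It remains to note that addition and multiplication are continuous in the fine $C^1$-topology; for the latter, use $|ab|_1\leq|a|_1|b|_1$.

\ref{r2} Let $\cA$ lie in the closure of $\Out(p,h)$, and let $V_i$ be the vector fields of $p$. We adjoin the variables $(\eta,z)$ and put $\tilde V_i:=V_i+(V_ih)\,U$. Since $U$ commutes with all $V_i$ and annihilates the functions of $(x,y)$, we get
\[
[\tilde V_i,\tilde V_{i'}]=\big(V_iV_{i'}h-V_{i'}V_ih\big)\,U=0 .
\]
So the $\tilde V_i$ define a polynomial system $\tilde p$. Let $y$ be a solution of $p$, put $\tau(x):=h(x,y(x))$, and let $(\eta,z)$ be an integral curve of $U$ defined on $\R$. Then $(y,\eta\circ\tau,z\circ\tau)$ solves $\tilde p$. Thus $z\circ\tau\in\Out(\tilde p,\tilde h)$, where $\tilde h$ is the last coordinate.

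Let $g\in C^\infty(\R)$, $t\in\cA$ and $\eps\in C^0(\R^m,\R_{>0})$. The number $|g\circ\tau-g\circ t|_1(x)$ depends continuously on $x$ and the $1$-jet of $\tau-t$ at $x$, and is zero when this jet is zero. Hence we can choose $\tau\in\Out(p,h)$ with
\[
|\tau-t|<1,\qquad|g\circ\tau-g\circ t|_1<\eps/2 .
\]
Then $\tau$ has compact sublevel sets and a minimum $c$. So there is a $\delta\in C^0([c,\infty),\R_{>0})$ with $(\delta\circ\tau)\,(1+|d\tau|)\leq\eps/2$ on $\R^m$. The curve from \ref{onevar} satisfies $|z\circ\tau-g\circ\tau|_1\leq\eps/2$, and therefore $|z\circ\tau-g\circ t|_1<\eps$.
\end{proof}

In particular, the set $\{|x|^2\}^\circ$ of all smooth functions of $|x|^2$ is reachable. Adding such a function with high plateaus will remove the growth assumption in \ref{reach}\ref{r2}. It will also let us prescribe a function independently on infinitely many shells.

\begin{definition}
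For $l\in\N$, let $\Sigma_l:=\{x\in\R^m\mid l-1\leq|x|^2\leq l+1\}$. A set $\cA\subseteq C^\infty(\R^m)$ is \textbf{patchable} iff for each $e\in\{0,1,2\}$, there is a reachable set $\cR_e$ with this property: for every family $(a_l)_{l\in e+3\N}$ in $\cA$, some $a\in\cR_e$ satisfies $a=a_l$ on $\Sigma_l$ for all $l\in e+3\N$.
\end{definition}

\begin{lemma}\label{patch}
Each set $\{x_i\}$ is patchable. If $\cA,\cB$ are patchable, then so are $\cA+\cB$, $\cA\cB$ and $\cA^\circ$.
\end{lemma}
\begin{proof}
By \ref{reach}\ref{r1}, only $\cA^\circ$ needs an argument. We fix $e$ and a set $\cR_e$ for $\cA$, and we let $l$ run through $e+3\N$. Let $\cR$ consist of those functions in $\cR_e+\{|x|^2\}^\circ$ that tend to $+\infty$ at infinity. By \ref{reach}, $\cR^\circ$ is reachable. We show that it has the required property.

Let $g_l\in C^\infty(\R)$ and $t_l\in\cA$ be given. We take $t\in\cR_e$ with $t=t_l$ on each $\Sigma_l$, and put $M_l:=\max\{|t(x)|\mid|x|^2\leq l+2\}$. Recursively, we choose numbers $c_l$ so large that the intervals $I_l:=[c_l-M_l,c_l+M_l]$ satisfy
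\[
\min I_l\geq l,\qquad\min I_{l+3}>\max I_l .
\]
Let $\lambda\in C^\infty(\R)$ be nondecreasing and equal to $c_l$ on each $[l-1,l+1]$, and let $\tau(x):=t(x)+\lambda(|x|^2)$. For $l-1\leq|x|^2\leq l+2$, we have $\tau(x)\geq c_l-M_l\geq l$. Thus $\tau\in\cR$. On $\Sigma_l$, the function $\tau$ equals $t_l+c_l$ and takes values in $I_l$. The $I_l$ are disjoint and form a locally finite family. So there is a $g\in C^\infty(\R)$ with $g(s)=g_l(s-c_l)$ on each $I_l$. Now $g\circ\tau\in\cR^\circ$ equals $g_l\circ t_l$ on $\Sigma_l$.
\end{proof}

We fix a $\theta\in C^\infty(\R)$ with support in $[-1,1]$ and $\sum_{l\in\Z}\theta(s-l)=1$ for all $s\in\R$.

\begin{lemma}\label{cubes}
There is a patchable set $\cK$ such that for every $a\in C^\infty(\R^m)$, every compact $S\subset\R^m$ and every $\eps\in\R_{>0}$, some $b\in\cK$ satisfies $|b-a|_1<\eps$ on $S$.
\end{lemma}
\begin{proof}
Let $\cK$ be the set of all functions of the form
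\begin{equation}\label{formula}
\sum_{\kappa\in\{0,1,2\}^m}\Big(\prod_{i=1}^m\vartheta_{\kappa i}(x_i)\Big)\Big(g_{\kappa0}(t_\kappa)+\sum_{i=1}^mx_i\,g_{\kappa i}(t_\kappa)\Big),
\qquad t_\kappa=\sum_{i=1}^m\psi_{\kappa i}(x_i),
\end{equation}
with arbitrary $\vartheta_{\kappa i},\psi_{\kappa i},g_{\kappa i}\in C^\infty(\R)$. It is contained in a set that arises from the sets $\{x_i\}$ by finitely many of the operations in \ref{patch}. Hence it is patchable.

For $\delta\in(0,1]$ and $\mu\in\Z^m$, let $\theta_\mu(x):=\prod_i\theta(x_i/\delta-\mu_i)$, and let $a_\mu$ be the Taylor polynomial of degree one of $a$ at $\delta\mu$. We choose $R\in\N$ with $S\subseteq[-\delta R,\delta R]^m$ and put
\[
b:=\sum_{\mu\in\{-R,\dots,R\}^m}\theta_\mu a_\mu .
\]
On $S$, all other $\theta_\mu$ vanish together with their derivatives. So $b-a$ has the same $1$-jet there as $\sum_\mu\theta_\mu\cdot(a_\mu-a)$. At most $3^m$ of the supports of the $\theta_\mu$ contain a given point of $S$. For each of these $\mu$, we have at that point
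\[
|a_\mu-a|=O(\delta^2),\qquad|da_\mu-da|=O(\delta),\qquad|\theta_\mu|=O(1),\qquad|d\theta_\mu|=O(1/\delta),
\]
uniformly on $S$. Thus $|b-a|_1<\eps$ holds on $S$ when $\delta$ is small.

It remains to write $b$ in the form \eqref{formula}. For given $\kappa$ and $i$, let $l$ run through the integers with $|l|\leq R$ and $l\equiv\kappa_i\bmod3$. We put $\vartheta_{\kappa i}(s):=\sum_l\theta(s/\delta-l)$. The intervals $[\delta(l-1),\delta(l+1)]$ are disjoint, and we let $\psi_{\kappa i}$ take the constant value $(2R+1)^{i-1}l$ on the interval with index $l$. Then $\prod_i\vartheta_{\kappa i}(x_i)$ is the sum of the $\theta_\mu$ with $\mu\in\{-R,\dots,R\}^m$ and $\mu\equiv\kappa\bmod3$. On the support of such a $\theta_\mu$, the function $t_\kappa$ has the constant value $\sum_i(2R+1)^{i-1}\mu_i$, and this integer determines $\mu$. We choose $g_{\kappa0},\dots,g_{\kappa m}$ so that their values at this integer are the coefficients of $a_\mu$. Then \eqref{formula} equals $b$.
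\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
By combining $k$ copies of a system, we may assume $k=1$. So we have to show that $C^\infty(\R^m)$ is reachable. Let $\cR_0,\cR_1,\cR_2$ be reachable sets that witness the patchability of $\cK$. The functions $\chi_l(x):=\theta(|x|^2-l)$ with $l\in\N$ form a partition of unity, and $\chi_l$ is supported in $\Sigma_l$. Each $\chi^e:=\sum_{l\in e+3\N}\chi_l$ is a smooth function of $|x|^2$. By \ref{reach}, the set
\[
\cR:=\{\chi^0\}\cR_0+\{\chi^1\}\cR_1+\{\chi^2\}\cR_2
\]
is reachable. It suffices to check that $\cR$ is dense.

Let $a\in C^\infty(\R^m)$ and $\eps\in C^0(\R^m,\R_{>0})$. By \ref{cubes}, there are $b_l\in\cK$ with $|\chi_l|_1\,|b_l-a|_1<\eps/3$ on $\Sigma_l$. No point lies in more than three shells, so $b:=\sum_l\chi_lb_l$ satisfies $|b-a|_1<\eps$. For each $e$, some $b^e\in\cR_e$ equals $b_l$ on $\Sigma_l$ for all $l\in e+3\N$. Hence $b=\sum_e\chi^eb^e\in\cR$.
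\end{proof}

\section{Proof of the main theorem}\label{secmain}

A component of a regular level set of a map to $\R^k$ has trivial normal bundle. Inside euclidean space, level sets would thus yield only stably parallelizable manifolds. We therefore need an ambient variety that can absorb any tangent bundle.

\begin{lemma}\label{ambient}
For every $n$, there are numbers $m,k\geq1$ and a smooth closed rational subvariety $A\subset\Aff^m$ over $\Q$ of dimension $n+k$ such that every $n$-manifold is diffeomorphic to a closed submanifold of $A(\R)$ with trivial normal bundle.
\end{lemma}
\begin{proof}
Let $\nu:=2n+1$, and let $G:=\{P\in\Mat_\nu\mid P^2=P,\ \tr P=n\}$ be the variety of projections of rank $n$. Via $P\mapsto\im P$, it is a Zariski locally trivial bundle of affine spaces over $\Gr(n,\nu)$. With respect to the splitting $\im P\oplus\ker P$, the tangent space $T_PG$ consists of the off-diagonal block matrices. The space $\mathfrak c_P$ of matrices that commute with $P$ consists of the block diagonal ones. Hence $T_PG\oplus\mathfrak c_P=\Mat_\nu$. We define
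\[
A:=\{(P,B,v,w)\in G\times\Mat_\nu\times\Aff^\nu\times\Aff^\nu\mid PB=BP,\ Pv=v\}.
\]
This is a vector bundle over $G$. So it is smooth and rational, of dimension $n+k$ with $k:=\nu^2+\nu$.

By Whitney's theorem, a given $n$-manifold $L$ can be regarded as a closed submanifold of $\R^\nu$. Let $P_w$ be the orthogonal projection onto $T_wL$. Then $\iota(w):=(P_w,0,0,w)$ is a closed embedding $L\to A(\R)$. With $P=P_w$, we have
\[
T_{\iota(w)}A(\R)=T_PG\oplus\mathfrak c_P\oplus\im P\oplus\R^\nu .
\]
The last component of $d\iota$ is the inclusion of $T_wL=\im P$. Therefore
\[
(T_PG\oplus\mathfrak c_P)\oplus(\im P\oplus\ker P)
\]
is a complement of $d\iota(T_wL)$. Addition within the two parentheses identifies it with $\Mat_\nu(\R)\oplus\R^\nu$, smoothly in $w$.
\end{proof}

\begin{theorem}\label{affine}
For every $n$, there are a smooth affine rational variety $W$ over $\Q$ and an $n$-dimensional algebraic foliation $\G$ on $W$ such that every connected $n$-manifold is diffeomorphic to a real leaf of $\G$ which is a closed submanifold of $W(\R)$ and has trivial holonomy.
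\end{theorem}
\begin{proof}
We take $A,m,k$ from \ref{ambient}, and $p,h$ from \ref{universal}. The variety $M:=A\times\Aff^D$ has dimension $n+k+D$. On it, we consider the $D+k$ one-forms
\begin{equation}\label{forms}
\omega_\alpha:=dy_\alpha-\sum_{i=1}^mp_{\alpha i}\,dx_i\quad(1\leq\alpha\leq D),\qquad dh_1,\dots,dh_k .
\end{equation}
Let $M'\subseteq M$ be the Zariski open set where they are linearly independent; we will see below that it has real points. We choose regular functions $c_1,\dots,c_r\in\Q[M]$ with common zero set $M\setminus M'$, and put
\[
W:=\{c_1^2+\dots+c_r^2\neq0\}\subseteq M .
\]
Then $W$ is affine, $W\subseteq M'$, and $W(\R)=M'(\R)$. Let $\G\subseteq TW$ be the common kernel of the forms \eqref{forms}. It is a subbundle of rank $n$. Because the $V_i$ commute, each $d\omega_\alpha$ lies in the ideal generated by $\omega_1,\dots,\omega_D$. This holds on $\Aff^{m+D}$ and hence on $W$. The other forms in \eqref{forms} are closed. So $\G$ is an algebraic foliation.

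Let $L$ be a connected $n$-manifold, embedded in $A(\R)$ as in \ref{ambient}. Let $B\subset\R^k$ be the closed unit ball. We choose a tubular neighborhood $L\times\R^k\hookrightarrow A(\R)$ so thin that each $\{w\}\times B$ has diameter $\leq1$ in $\R^m$. Then $L\times B$ is properly embedded in $\R^m$. Hence the projection $L\times B\to B$ extends to a smooth map $a\colon\R^m\to\R^k$. Moreover, for all $\tilde a$ in some fine $C^1$-neighborhood of $a$, the difference $\rho:=\tilde a-a$ satisfies
\[
|\rho(w,b)|<\tfrac12,\qquad\|\partial_b\rho(w,b)\|<\tfrac12\qquad\text{for all }(w,b)\in L\times B .
\]
By \ref{universal}, we can take $\tilde a(x)=h(x,y(x))$ for a solution $y$ of $p$.

For each $w\in L$, the map $b\mapsto-\rho(w,b)$ is a contraction of $B$ into its interior. Its fixed point $\sigma(w)$ is the only zero of $b\mapsto\tilde a(w,b)=b+\rho(w,b)$ in $B$. As $\partial_b\tilde a$ is invertible, $\sigma$ is smooth. Its graph $L'$ is a closed submanifold of $A(\R)$ diffeomorphic to $L$. Along $L'$, the restriction of $\tilde a$ to $A(\R)$ vanishes and has surjective differential. We put
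\[
\Lambda:=\{(x,y(x))\mid x\in L'\}\subset M(\R).
\]
At a point of $\Lambda$, the forms $\omega_\alpha$ are independent, and their common kernel is the tangent space of the graph of $y|_{A(\R)}$. On that graph, $h$ is given by $\tilde a$. Thus all the forms \eqref{forms} are independent along $\Lambda$, and they vanish on $T\Lambda$. This shows that $\Lambda\subset W(\R)$, and that $\Lambda$ is a connected $n$-dimensional integral manifold of $\G$. It is open in the leaf that contains it. Being a closed subset of $W(\R)$, it is the whole leaf.

Finally we consider the holonomy. The fields $V_i$ span a foliation of $\R^{m+D}$, and the graph of $y$ is a simply connected leaf of it. Let $\beta$ be the germ, at a point of $\Lambda$, of a submersion to $\R^D$ that defines this foliation. Continuation of $\beta$ along any loop in $\Lambda$ leads back to $\beta$. The restriction of $(\beta,h)$ to $W(\R)$ is a germ of a submersion that defines $\G$, and $h$ is globally defined. Therefore $\Lambda$ has trivial holonomy.
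\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Theorem \ref{zoom} with $K=\Q$ to the pair $(W,\G)$ from \ref{affine}, and put $X_n:=Y\times Z$ and $\F_n:=\F$. The number of connected components of the real locus is a birational invariant of smooth projective real varieties \cite[Section 3.4]{BCR}. Since $Y$ is rational, $Y(\R)$ is connected. As $Z(\R)$ is a torus, $X_n(\R)$ is connected too.

Let $L$ be a connected $n$-manifold, and let $\Lambda$ be the leaf provided by \ref{affine}. On the open set $W(\R)\times Z(\R)$, the foliation $\F_n$ is by \ref{zoom}\ref{z1} isomorphic to the product of $\G$ with the foliation of $Z(\R)$ by points. The image of $\Lambda\times\{0\}$ is therefore a leaf of $\F_n$ diffeomorphic to $L$ which is embedded, has trivial holonomy, and is closed in this open set. By \ref{zoom}\ref{z2}, each other leaf in its closure is a coset of a connected Lie subgroup of a torus, hence a product of circles and lines.
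\end{proof}

\end{document}
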